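\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{HCL}{The Hypergraph Container Lemma}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\ex{\operatorname{ex}}
\def\E{\mathbb{E}}
\def\G{\mathcal{G}}
\def\EE{\mathcal{E}}
\def\T{\mathcal{T}}

\title{Maximum-size $K_{s,t}$-free subgraphs of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $n^{-1/3}(\log n)^7\le p=o(1)$, then with high probability the largest $C_4$-free subgraph of $G(n,p)$ has $(c+o(1))\sqrt p\,n^{3/2}$ edges, for an explicit constant $c=0.278\ldots$. We obtain the corresponding asymptotic formula for every $K_{2,t}$ and for $K_{3,3}$, and an upper bound for every $K_{s,t}$. We also show that there are $2^{(1+o(1))\ex(n,K_{3,3})}$ graphs on $n$ vertices containing no $K_{3,3}$.
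\end{abstract}

\maketitle

\section{Introduction}

In 1954, K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST} showed that a $K_{s,t}$-free graph on $n$ vertices has $O(n^{2-1/s})$ edges. F\"uredi~\cite{Fupper} improved the constant, proving for $2\le s\le t$ that
\begin{equation}\label{eq:furedi}
\ex(n,K_{s,t})\le\Big(\frac\beta2+o(1)\Big)n^{2-1/s},\qquad\text{where}\quad\beta=(t-s+1)^{1/s}.
\end{equation}
This is asymptotically sharp when $s=2$ and when $s=t=3$, see~\cite{Brown,ERS,Fnew}.

We will find the asymptotic form of this result in a sparse random graph. Write $\ex(G,H)$ for the largest number of edges in an $H$-free subgraph of $G$. For each $s\ge2$, define $z_s>0$ and $c_s$ by
$$\frac{e^{z_s}-1}{z_s}=\frac{2s-1}{2s-2}\qquad\text{and}\qquad c_s=\frac s{s-1}\,z_s^{1/s}\,e^{-(2-1/s)z_s}.$$
Thus $c_2=0.556\ldots$ and $c_3=0.552\ldots$.

\begin{thm}\label{thm:main}
Let $2\le s\le t$, and let $n^{-(s-1)/(st-1)}(\log n)^7\le p=o(1)$. Then with high probability
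$$\ex\big(G(n,p),K_{s,t}\big)\le\Big(\frac{c_s\beta}2+o(1)\Big)p^{1-1/s}n^{2-1/s}.$$
Whenever~\eqref{eq:furedi} is asymptotically sharp, and in particular if $s=2$ or $s=t=3$, with high probability
$$\ex\big(G(n,p),K_{s,t}\big)=\big(c_s+o(1)\big)\,p^{1-1/s}\,\ex(n,K_{s,t}).$$
\end{thm}

Only the logarithmic factor in the lower bound on $p$ can be improved. Indeed, the deletion method gives a $K_{s,t}$-free subgraph with $\Omega\big(\min\{pn^2,n^{2-(s+t-2)/(st-1)}\}\big)$ edges, which violates the upper bound when $1/n\ll p\ll n^{-(s-1)/(st-1)}$. Some upper bound on $p$ is also needed, since $c_s<1$. We do not treat constant $p$.

For non-bipartite $H$, the asymptotics of $\ex(G(n,p),H)$ were found by Conlon and Gowers~\cite{CG} and Schacht~\cite{Sch}. The container method of Balogh, Morris and Samotij~\cite{BMS} and Saxton and Thomason~\cite{ST} gives another proof, and Collares and Morris~\cite{CM} iterated it to obtain an asymptotically sharp random version of Sperner's theorem. In these results the answer is $p$ times the extremal number, so it suffices to find containers of nearly extremal size.

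Bipartite graphs behave differently. Following work of F\"uredi~\cite{Frandom}, of Haxell, Kohayakawa and \L uczak~\cite{HKL}, and of Kohayakawa, Kreuter and Steger~\cite{KKS} on even cycles, Morris and Saxton~\cite{MS} obtained the bound $O(p^{1-1/s}n^{2-1/s})$ in essentially the range of Theorem~\ref{thm:main}. They also gave the construction that we use for the lower bound: blow up an extremal graph, and replace each edge by a matching. Here the containers are necessarily far larger than the extremal graph, and their size alone does not determine the constant. To our knowledge, no asymptotic formula was previously known in this regime for any bipartite graph containing a cycle.

The proof also applies to counting. Erd\H{o}s, Frankl and R\"odl~\cite{EFR} showed that there are $2^{(1+o(1))\ex(n,H)}$ graphs on $[n]$ with no copy of a given non-bipartite graph $H$, and suggested that bipartite graphs behave in the same way. This is false for $C_6$~\cite{MS}. For $K_{s,t}$, Balogh and Samotij~\cite{BS} proved the bound $2^{O(n^{2-1/s})}$, extending a theorem of Kleitman and Winston~\cite{KW}. Recently Yang proved that the suggested formula holds for $C_4$~\cite{Y1}, and found the asymptotics of the logarithm of the number of Sidon sets~\cite{Y2}. We obtain the following result.

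\begin{thm}\label{thm:count}
For $3\le s\le t$, there are at most $2^{(\beta/2+o(1))n^{2-1/s}}$ graphs on $[n]$ containing no $K_{s,t}$. In particular, the number of $K_{3,3}$-free graphs on $[n]$ is $2^{(1+o(1))\ex(n,K_{3,3})}$.
\end{thm}

Both theorems come from a description of the $K_{s,t}$-free subgraphs of a container. A \emph{splitting} of a graph $\Gamma$ is obtained by replacing each vertex by one or more new vertices, and sharing out its edges among them. We identify the edges of the splitting with those of $\Gamma$, and graphs with their edge sets. Given a real number $k$ with
\begin{equation}\label{eq:k}
1\le k\le n^{(s-1)/(st-1)}(\log n)^{-7},
\end{equation}
we set
$$D=k^{1/s}n^{1-1/s},\qquad m=nD/k\qquad\text{and}\qquad\varphi(\lambda)=\min\{2\lambda,\lambda^{1-1/s}\}.$$
We will take $k=1/p$ for Theorem~\ref{thm:main} and $k=1$ for Theorem~\ref{thm:count}. Our main tool says that every $K_{s,t}$-free graph is essentially a matching in one of a few graphs, whose degrees satisfy a weighted form of~\eqref{eq:furedi}.

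\begin{thm}\label{thm:structure}
Let $2\le s\le t$ and $\eps>0$, let $n$ be sufficiently large, and let $k$ satisfy~\eqref{eq:k}. There is a family $\T$ of triples $(T,B,\EE)$, where $T\subset K_n$, $B$ is a splitting of a subgraph of $K_n\setminus T$, and $\EE$ is a set of pairs of edges of $B$, with the following properties.
\begin{enumerate}
\item[$(a)$] For every $K_{s,t}$-free $G\subset K_n$ there is a triple such that $T\subset G\subset T\cup E(B)$, and any two edges of $G$ that share a vertex in $B$ form a pair in $\EE$.
\item[$(b)$] Every triple satisfies $|T|\le\eps m$, $|\EE|\le\eps k^2m$ and
$$\sum_{v\in V(B)}\varphi\big(d_B(v)/k\big)\le(\beta+\eps)m.$$
\item[$(c)$] $\sum_{(T,B,\EE)\in\T}k^{-|T|}\le e^{\eps m}$.
\end{enumerate}
\end{thm}

The constant $c_s$ then arises from an extremal problem about matchings in random subgraphs of an arbitrary graph $B$, which we solve in Lemma~\ref{lem:matching}.

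We construct the containers in Section~\ref{sec:containers}, and prove Theorem~\ref{thm:structure} in Section~\ref{sec:structure}. Section~\ref{sec:matchings} deals with matchings, and Section~\ref{sec:proofs} contains the deductions of Theorems~\ref{thm:main} and~\ref{thm:count}.

\section{Hypergraph containers}\label{sec:containers}

Fix $2\le s\le t$, and assume~\eqref{eq:k}. We write $q=n/D=(n/k)^{1/s}$, so that
\begin{equation}\label{eq:identities}
D=kq^{s-1},\qquad nD^s=kn^s\qquad\text{and}\qquad D^{s-1}=kqn^{s-2}.
\end{equation}
By~\eqref{eq:k}, we have
\begin{equation}\label{eq:range}
D/k^t\ge(\log n)^{7(st-1)/s},\qquad q/k\to\infty\qquad\text{and}\qquad q\ge n^{\Omega(1)}.
\end{equation}
The second assertion holds because $(q/k)^{s-1}=D/k^s\ge D/k^t$. For a tuple $S$ of vertices, $N(S)$ denotes its common neighbourhood.

For a family of sets $\G$, let $w_\tau(\G)=\sum_{A\in\G}\tau^{|A|}$. We use the following result of Campos and Samotij~\cite[Theorem~A]{CS}.

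\begin{HCL}
Let $\mathcal H$ be an $r$-uniform hypergraph on $V$, and let $0<\tau\le1/(8r^2)$. To each independent set $I$ one can assign a set $S$ with $|S|\le8r^2\tau|V|$, a set $C$ with $S\subset I\subset C\subset V$, and a family $\G$ of subsets of $C$ of size at least two, so that $C$ and $\G$ depend only on $S$, and:
\begin{enumerate}
\item[$(a)$] $w_\tau(\G)\le\tau|C|$, and every edge of $\mathcal H[C]$ contains a member of $\G$;
\item[$(b)$] $I$ contains no member of $\G$.
\end{enumerate}
\end{HCL}

Part~$(b)$ is not included in the statement in~\cite{CS}, but is established in the proof. In Section~3 of that paper it is shown that $I$ is independent in every hypergraph formed by the algorithm, and that the final hypergraph $\G$ is determined by $S$.

A \emph{cover} of a graph $\Gamma$ is a family $\G$ of sets of edges, each of size between $2$ and $st$, such that every copy of $K_{s,t}$ in $\Gamma$ contains a member of $\G$. A cover of $\Gamma$ is also a cover of every subgraph, and of every splitting. Indeed, two vertices that come from the same vertex are at distance more than two in the splitting, so a copy of $K_{s,t}$ in the splitting is also a copy in $\Gamma$. Note also that $\Gamma$ has a splitting with maximum degree at most $\lceil\Delta\rceil$ and at most $2e(\Gamma)/\Delta$ additional vertices.

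A cover of small weight rules out any large, evenly distributed collection of copies of $K_{s,t}$. To make this precise, let $\omega$ be a non-negative weight function on the labelled copies $(u_1,\ldots,u_s;x_1,\ldots,x_t)$ in $\Gamma$, and let $\|\omega\|$ be its total weight. A \emph{pattern} is a pair of non-empty sets $I\subset[s]$ and $L\subset[t]$; we always write $i=|I|$ and $\ell=|L|$. Let $\omega_{I,L}$ be the largest total weight of the copies in which the vertices $u_a$ $(a\in I)$ and $x_b$ $(b\in L)$ take prescribed values. The pattern is \emph{active} if some copy of positive weight contains a member of $\G$ spanning exactly these vertices. Every active pattern has $i\ell\ge2$.

\begin{lemma}\label{lem:spread}
If $\G$ is a cover of $\Gamma$ and $0<\tau\le1$, then
$$\|\omega\|\le O_{s,t}(1)\cdot w_\tau(\G)\cdot\max_{(I,L)\textup{ active}}\tau^{-i\ell}\omega_{I,L}.$$
\end{lemma}

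\begin{proof}
Each copy contains some $A\in\G$. Given $A$, there are $O_{s,t}(1)$ ways to choose the positions of its vertices. If these form the pattern $(I,L)$, then $|A|\le i\ell$, so the corresponding copies have weight at most $\tau^{|A|}\cdot\tau^{-i\ell}\omega_{I,L}$. Now sum over $A$.
\end{proof}

As in~\cite{CM,MS}, we apply the container lemma repeatedly, letting $\tau$ depend on the size of the current container.

\begin{prop}\label{prop:containers}
For every $\eps>0$ there is a constant $K$ such that, for large $n$, there is a family of triples $(T,\Gamma,\G)$ with the following properties. The graphs $T,\Gamma\subset K_n$ are edge-disjoint, $\G$ is a cover of $\Gamma$, and:
\begin{enumerate}
\item[$(a)$] for every $K_{s,t}$-free $G\subset K_n$ there is a triple such that $T\subset G\subset T\cup\Gamma$ and $G\setminus T$ contains no member of $\G$;
\item[$(b)$] $|T|\le\eps m$, $e(\Gamma)\le KnD$ and $w_{1/k}(\G)\le Km$;
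\item[$(c)$] the sum of $k^{-|T|}$ over all triples is at most $e^{\eps m}$.
\end{enumerate}
\end{prop}

\begin{proof}
Implicit constants in this proof depend only on $s$ and $t$. Let $J$ be a large constant. We start with $K_n$, and perform one step for each $j=\lceil\log_2n\rceil,\ldots,J$, in decreasing order. Before step $j$ the current graph will have at most $2^jnD$ edges. We apply the container lemma, with $\tau=1/(k2^jj^3)$, to the hypergraph of copies of $K_{s,t}$ in the current graph and to the edges of $G$ in that graph. We add $S$ to $T$, and continue with $\Gamma=C\setminus S$. Thus $|S|\le a:=8(st)^2m/j^3$, and $\Gamma$ has a cover with $w_\tau(\G)\le m/j^3$.

We must check that $e(\Gamma)\le2^{j-1}nD$. Suppose not, and put $\Delta=2^jD$ and $\kappa=\Delta^s/n^{s-1}=2^{js}k$. Pass to a splitting with at most $3n$ vertices and maximum degree at most $\lceil\Delta\rceil$. By convexity, $\sum_U|N(U)|=\Omega(n\Delta^s)$, where $U$ runs over the $s$-tuples of distinct vertices. For a small constant $c>0$, at least half of this sum comes from tuples with $|N(U)|\ge c\kappa$, and $c\kappa\ge t$ since $J$ is large. For each such $U$, give every copy $(U;X)$ weight $|N(U)|^{1-t}/(n\Delta^s)$. Then
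$$\|\omega\|=\Omega(1)\qquad\text{and}\qquad\omega_{I,L}=O\big(\kappa^{1-\ell}/(n\Delta^i)\big).$$
Since $w_\tau(\G)\le\tau n\Delta$, it follows that
$$w_\tau(\G)\,\tau^{-i\ell}\omega_{I,L}=O\Big(j^{3(i\ell-1)}\,2^{-j(s-i)(\ell-1)}\,(k^\ell/D)^{i-1}\Big).$$
If $i<s$ and $\ell\ge2$, this is as small as we wish when $J$ is large. If $i=s$, or if $\ell=1$ and $i\ge2$, it is $o(1)$ by~\eqref{eq:range}, since $j=O(\log n)$. This contradicts Lemma~\ref{lem:spread}.

The sum of $k^{-|S|}$ over the possible outcomes of step $j$ is at most
$$\sum_{b\le a}\frac{(2^jm)^b}{b!}\le\Big(\frac{e2^jm}a\Big)^a=e^{O(m/j^2)}.$$
The sets $S$ from different steps are disjoint. Hence, if $J$ is large, $(c)$ holds and $|T|\le\eps m$. The graph and cover from the last step satisfy $(a)$ and $(b)$ with $K=(2^JJ^3)^{st}$.
\end{proof}

\section{Balanced supersaturation and clusters}\label{sec:structure}

In this section we prove Theorem~\ref{thm:structure}. Fix $0<\eps<1$ and a triple $(T,\Gamma,\G)$ given by Proposition~\ref{prop:containers}. The letter $C$ now denotes a constant depending only on $s$, $t$ and $\eps$, which may change from line to line. Asymptotic notation may also depend on parameters declared to be fixed, but is uniform in $k$ and in the triple. By Lemma~\ref{lem:spread} with $\tau=1/k$,
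\begin{equation}\label{eq:test}
\text{if }\ nDk^{i\ell-1}\omega_{I,L}=o(1)\ \text{ for every active pattern, then }\ \|\omega\|=o(1).
\end{equation}

The plan is as follows. Think of two vertices as twins if they have $\Omega(D)$ common neighbours. We first show that two edges joining a vertex to a pair of twins almost always form a member of $\G$. Next we show that, inside a typical neighbourhood, being twins is nearly an equivalence relation. Its classes will be the vertices of $B$. Finally, we show that the common neighbourhood of $s$ typical vertices consists essentially of at most $t-1$ classes, and deduce the bound on the degrees of $B$.

To begin, take a splitting of $\Gamma$ with maximum degree at most $CD$, on a vertex set $V$ with $n\le|V|\le(1+\eps)n$. Then repeatedly delete all edges at a vertex of degree less than $\eps D$. We lose at most $2\eps nD$ edges, and obtain a graph $\Gamma_1$ whose non-zero degrees lie between $\eps D$ and $CD$.

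A \emph{cherry} is a pair of edges $\{ux,uy\}$. Its \emph{ends} are $x$ and $y$, and its \emph{codegree} is $|N(x,y)|$. At most $Kk^2m=KknD$ cherries belong to $\G$.

\begin{lemma}\label{lem:twins}
Fix $\sigma>0$. There is a set $Z$ of $o(n)$ vertices such that $\G$ contains all but $o(knD)$ of the cherries of $\Gamma_1$ that have codegree at least $\sigma D$ and both ends outside $Z$.
\end{lemma}

\begin{proof}
Fix $0<\delta<\sigma/2$. Let $U(u_1,u_2)$ be the set of $x\in N(u_1,u_2)$ with $\{xu_1,xu_2\}\notin\G$, and let $P$ be the graph formed by the pairs with $|U(u_1,u_2)|\ge\delta D$. Let $P'$ be a maximal subgraph of $P$ with maximum degree at most $\lceil k\rceil$. We claim that $e(P')=o(kn)$.

Suppose instead that $e(P')=\Omega(kn)$ along a subsequence. For a tuple $S=(u_1,\ldots,u_s)$ of distinct vertices with $u_1u_2\in P'$, put $W(S)=U(u_1,u_2)\cap N(S)$. Choosing first $u_1u_2$, then $x\in U(u_1,u_2)$, and then $s-2$ further neighbours of $x$, we see that
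$$\sum_S|W(S)|=\Omega(knD^{s-1}).$$
There are $O(kn^{s-1})$ tuples $S$. By~\eqref{eq:identities}, at least half of the sum therefore comes from tuples with $|W(S)|\ge\gamma kq$, for some constant $\gamma>0$. For each such $S$, give every copy $(S;X)$ with $X\subset W(S)$ weight $|W(S)|^{1-t}/(knD^{s-1})$. Then $\|\omega\|=\Omega(1)$.

Prescribe a vertex $x$ and the vertices $u_a$ with $a\in I$. The number of tuples $S\subset N(x)$ that remain is $O(D^{s-i})$ if $\{1,2\}\subset I$. Otherwise it is $O(kD^{s-i-1})$, by the bound on the degrees of $P'$. Each tuple contributes at most $(\gamma kq)^{1-\ell}/(knD^{s-1})$ to $\omega_{I,L}$. Hence
$$nDk^{i\ell-1}\omega_{I,L}=\begin{cases}O\big((k^\ell/D)^{i-2}(k/q)^{\ell-1}\big)&\text{if }\{1,2\}\subset I,\\ O\big((k^\ell/D)^{i-1}q^{1-\ell}\big)&\text{otherwise.}\end{cases}$$
By~\eqref{eq:range}, this is $o(1)$ unless $\ell=1$ and either $i=1$ or $I=\{1,2\}$. These patterns are not active, the latter by the definition of $U$. This contradicts~\eqref{eq:test}, and proves the claim.

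Let $Z$ be the set of vertices of degree $\lceil k\rceil$ in $P'$, so $|Z|=o(n)$. Every edge of $P$ avoiding $Z$ belongs to $P'$, so these pairs are the ends of $o(knD)$ cherries. A pair outside $P$ with at least $\sigma D$ common neighbours forms the ends of at least $\sigma D/2$ cherries in $\G$. There are thus at most $2Kkn/\sigma$ such pairs, and they account for at most $(2K\delta/\sigma)knD$ cherries outside $\G$. The lemma follows by letting $\delta\to0$ sufficiently slowly.
\end{proof}

A \emph{clustering} of a graph is a partition of each neighbourhood $N(u)$ into sets called the \emph{clusters at $u$}. A cherry $\{ux,uy\}$ is \emph{internal} if $x$ and $y$ lie in the same cluster at $u$.

\begin{lemma}\label{lem:clusters}
There exist a graph $\Gamma_2\subset\Gamma_1$ with $e(\Gamma_1)-e(\Gamma_2)\le2\eps nD$, a clustering of $\Gamma_2$ with clusters of size at most $Ck$, and a number $\sigma=o(1)$, such that in $\Gamma_2$:
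\begin{enumerate}
\item[$(a)$] all but $o(knD)$ internal cherries belong to $\G$;
\item[$(b)$] all but $o(knD)$ cherries of codegree at least $\sigma D$ are internal.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof codegrees are measured in $\Gamma_1$, which only strengthens $(b)$. Fix a small $\eta>0$. By the pigeonhole principle, there is a term $\sigma$ among the first $\lceil K/\eta\rceil$ terms of the sequence $\eta,\eta^5,\eta^{25},\ldots$ such that at most $\eta knD$ cherries in $\G$ have codegree in $[\sigma^5D,\sigma D)$. Apply Lemma~\ref{lem:twins} with $\sigma^5$, and delete the edges meeting $Z$. Of the remaining cherries, at most $CknD$ have codegree at least $\sigma^5D$, and at most $2\eta knD$ have codegree in $[\sigma^5D,\sigma D)$.

Call two distinct vertices outside $Z$ \emph{twins} if they have at least $\sigma D$ common neighbours. Each such pair has at least $\sigma D/2$ of its cherries in $\G$, or at least $\sigma D/2$ outside $\G$. By Lemma~\ref{lem:twins}, there are therefore at most $Ckn/\sigma$ pairs of twins. Delete all edges at the vertices with more than $k/\sigma^2$ twins; there are at most $C\sigma n$ such vertices. Then delete each edge lying in more than $Mk$ remaining cherries of codegree at least $\sigma^5D$, where $M=M(s,t,\eps)$ is chosen so that this removes at most $\eps nD$ edges. The resulting graph $\Gamma_2$ has the required number of edges.

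Call $(u;x,y,z)$ \emph{open} if $x,y,z$ are distinct neighbours of $u$ in $\Gamma_2$, and $x$ is a twin of both $y$ and $z$, but $y$ and $z$ are not twins. Choosing $x,y,z,u$ in this order, we find that at most
$$|V|\cdot(k/\sigma^2)^2\cdot\sigma^5D\le2\eta k^2nD$$
open tuples have $|N(y,z)|<\sigma^5D$. In every other open tuple, the cherry $\{uy,uz\}$ has codegree in $[\sigma^5D,\sigma D)$, and given this cherry there are at most $Mk$ choices for $x$. So there are at most $C\eta k^2nD$ open tuples in all.

We now form the clusters by the minimum-hashing rule of Broder~\cite{Bro}. Fix $u$, and for $x\in N(u)$ let $A_x$ consist of $x$ and its twins in $N(u)$. Thus $|A_x|\le Mk+1$. Put each $x$ with $|A_x|\le\sqrt\eta\,k$ in a cluster by itself. Order $N(u)$ uniformly at random, and group the other vertices $x$ according to the first element of $A_x$. Each cluster lies in a single set $A_y$, and so has size at most $Ck$.

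Consider two vertices $x,y$ of the second kind. They are placed together with probability $|A_x\cap A_y|/|A_x\cup A_y|$. If they are twins, every element of $A_x\triangle A_y$ gives an open tuple. If they are not, every element of $A_x\cap A_y$ does. Summing over $u$, the expected number of twin pairs separated, plus that of non-twin pairs placed together, is therefore at most
$$2e(\Gamma_2)\sqrt\eta\,k+\frac{C\eta k^2nD}{\sqrt\eta\,k}\le C\sqrt\eta\,knD.$$
Fix orders for which this bound holds. By Lemma~\ref{lem:twins}, all but $o(knD)$ cherries whose ends are twins belong to $\G$. Both $(a)$ and $(b)$ follow by letting $\eta\to0$ sufficiently slowly.
\end{proof}

For the rest of the section we work in $\Gamma_2$. Let $S$ be an $s$-tuple of distinct vertices. Partition $N(S)$ into \emph{cells}, where two vertices lie in the same cell if they lie in the same cluster at every $u\in S$. Let $N^*(S)$ be what remains of $N(S)$ when its $t-1$ largest cells are removed.

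\begin{lemma}\label{lem:cells}
We have $\sum_S|N^*(S)|=o(kn^s)$.
\end{lemma}

\begin{proof}
Fix $\delta>0$. The tuples with $|N(S)|<\delta k$ contribute at most $C\delta kn^s$, so it suffices to consider the others. For each of these, give weight $|N(S)|^{1-t}/(nD^s)$ to every copy $(S;X)$ in which the vertices of $X$ lie in distinct cells. When $X$ is chosen one vertex at a time, there are at least $|N^*(S)|$ choices for each vertex after the first. The total weight is thus at least
$$\frac1{nD^s}\sum_S|N(S)|\bigg(\frac{|N^*(S)|}{|N(S)|}\bigg)^{t-1}.$$
Since $\sum_S|N(S)|=O(nD^s)$ and $nD^s=kn^s$, by H\"older's inequality it is enough to show that the total weight is $o(1)$.

If two vertices of $X$ have at least $\sigma D$ common neighbours, then with some $u\in S$ they form one of the $o(knD)$ exceptional cherries of Lemma~\ref{lem:clusters}$(b)$. Each such cherry accounts for weight $O\big(D^{s-1}(\delta k)^{-1}/(nD^s)\big)$, so these copies have total weight $o(1)$.

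Let $\omega$ be the weight function on the remaining copies. Given the prescribed vertices of a pattern, there are $O(D^{s-i})$ choices for $S$, and at most $(\sigma D)^{s-i}$ if $\ell\ge2$. Each contributes at most $(\delta k)^{1-\ell}/(nD^s)$. Hence $nDk^{i\ell-1}\omega_{I,L}$ is $O\big((k^\ell/D)^{i-1}\big)$ if $i\ge2$, and is $O(\sigma^{s-1})$ if $i=1$ and $\ell\ge2$. By~\eqref{eq:test}, we have $\|\omega\|=o(1)$.
\end{proof}

Lemma~\ref{lem:cells} would be enough to prove Theorem~\ref{thm:structure} with $(t-1)^{1/s}$ in place of $\beta$. To reach $\beta$ when $s\ge3$, we need a similar statement for tuples $S$ chosen inside the common neighbourhood of $s-1$ vertices. For $X=(x_1,\ldots,x_{s-1})\in V^{s-1}$ and $S\in N(X)^s$, call $(S,X)$ \emph{good} if the entries of $S$ are distinct and those of $X$ lie in distinct cells of $N(S)\setminus N^*(S)$. Otherwise call it \emph{bad}.

\begin{lemma}\label{lem:good}
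Fix $\delta>0$. For $X\in V^{s-1}$ with $|N(X)|\ge\delta kq$ and $S\in N(X)^s$, let
$$\pi(S,X)=\frac{|N(X)|^{1-s}}{nD^{s-1}},$$
and let $\pi(S,X)=0$ otherwise. The bad pairs have total $\pi$-mass $o(1)$.
\end{lemma}

\begin{proof}
The total mass of $\pi$ is $O(1)$. Since $Dq=n$, there is a constant $C_0=C_0(\delta)$ with
\begin{equation}\label{eq:atom}
\pi(S,X)\le C_0/(k^{s-1}n^s).
\end{equation}
Moreover, the pairs in which $x_1$ and $i\ge1$ entries of $S$ are prescribed have mass
\begin{equation}\label{eq:marginal}
O\big((kq)^{1-i}/(nD)\big),
\end{equation}
because there are $O(D^{s-2})$ choices for the rest of $X$. Pairs in which $S$ has a repeated entry have mass $O(1/(kq))$, and we ignore them from now on. Pairs in which two entries of $X$ lie in the same cell have mass $O(k/D)$, since these entries lie in the same cluster at $u_1$. It remains to bound the mass of the pairs in which $X$ meets $N^*(S)$.

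Write $\pi(S)=\sum_X\pi(S,X)$, and define $\kappa(S)\ge0$ by $\pi(S)=2C_0\kappa(S)^{s-1}/n^s$. Let $\Lambda\to\infty$ slowly. We first show that the tuples with $\kappa(S)\ge\Lambda$ have mass $o(1)$.

For such an $S$, call a vertex $x$ \emph{light} if the conditional probability under $\pi$ that $x_1=x$, given $S$, is at most $1/(k\kappa(S))$. Let $\rho_S(x)$ be this probability if $x$ is light, and zero otherwise. At most $k\kappa(S)$ vertices are not light, so by~\eqref{eq:atom} the tuples $X$ with no light entry carry at most half of $\pi(S)$. By symmetry, $\sum_x\rho_S(x)\ge1/(2s)$. Give each copy $(S;y_1,\ldots,y_t)$ the weight $\pi(S)\prod_b\rho_S(y_b)$. Since $\rho_S\le1/\Lambda$, the requirement that the $y_b$ be distinct has a negligible effect, and so
$$\|\omega\|=\Omega\bigg(\sum_{\kappa(S)\ge\Lambda}\pi(S)\bigg).$$

We bound $nDk^{i\ell-1}\omega_{I,L}$ in two parts. By~\eqref{eq:marginal}, the tuples with $\kappa(S)\ge k^{i-1}$ contribute
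$$O\Big(k^{i\ell-1}(kq)^{1-i}\big(k\max\{\Lambda,k^{i-1}\}\big)^{1-\ell}\Big).$$
This is $O(\Lambda^{1-\ell})$ if $i=1$, and $O(q^{1-i})$ if $i\ge2$. Tuples with $\Lambda\le\kappa(S)<k^{i-1}$ exist only if $i\ge2$. There are $O(D^{s-i})$ of them consistent with the prescribed vertices, and each has weight at most $\pi(S)(k\kappa(S))^{-\ell}$. Their contribution is therefore
$$O\Big((k^\ell/D)^{i-1}\max_{1\le\kappa\le k^{i-1}}\kappa^{s-1-\ell}\Big)=O\big((k^t/D)^{i-1}\big).$$
By~\eqref{eq:test}, it follows that $\|\omega\|=o(1)$, as we wanted.

Finally, consider the tuples with $\kappa(S)<\Lambda$. Only $O(n^s/\Lambda^s)$ of them have $|N(S)|>\Lambda^sk$, and these have mass $O(1/\Lambda)$. For the others, by~\eqref{eq:atom}, the pairs in which $X$ meets $N^*(S)$ have mass
$$O\bigg(\frac{(\Lambda^sk)^{s-2}}{k^{s-1}n^s}\sum_S|N^*(S)|\bigg).$$
By Lemma~\ref{lem:cells}, this is $o(1)$ if $\Lambda$ grows sufficiently slowly.
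\end{proof}

We finish with a weighted version of the double counting behind~\eqref{eq:furedi}, cf.~\cite{Fupper,Nik}.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $B$ be the splitting of $\Gamma$ which has one vertex for each cluster of $\Gamma_2$, and in which the at most $4\eps nD$ deleted edges are isolated edges. Let $\EE$ be the set of internal cherries that are not in $\G$. Properties $(a)$ and $(c)$ and the bound on $|T|$ follow from Proposition~\ref{prop:containers}, and $|\EE|=o(k^2m)$ by Lemma~\ref{lem:clusters}$(a)$. It remains to bound the degrees.

If $x$ lies in the cluster $Q$ at $u$, put $h(u,x)=\min\{2,(k/|Q|)^{1/s}\}$. If $x\notin N(u)$, put $h(u,x)=0$. The non-zero values of $h$ lie between $1/C$ and $2$. Writing $f(u)=\sum_xh(u,x)$, we have
\begin{equation}\label{eq:phi}
\sum_{v\in V(B)}\varphi\big(d_B(v)/k\big)\le\frac1k\sum_{u\in V}f(u)+16\eps m.
\end{equation}
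A cell $Q$ of $N(S)$ is contained in a cluster at each $u\in S$, and hence
\begin{equation}\label{eq:cell}
\sum_{x\in Q}\prod_{u\in S}h(u,x)\le k.
\end{equation}

For any tuple $X$, let $a(X)=\sum_{u\in V}\prod_{x\in X}h(u,x)$. When $X\in V^{s-1}$, expand $a(X)^s$ as a sum over $S\in N(X)^s$, and let $b(X)$ be the proportion of this sum that comes from bad pairs $(S,X)$. Then $a(X)b(X)$ is at most $C|N(X)|^{1-s}$ times the number of these bad pairs. For any fixed $\delta>0$, the sum of $a(X)$ over tuples with $|N(X)|<\delta kq$ is at most $C\delta nD^{s-1}$, by~\eqref{eq:identities}. Lemma~\ref{lem:good} therefore gives
\begin{equation}\label{eq:bad}
\sum_{X\in V^{s-1}}a(X)b(X)=o(nD^{s-1}).
\end{equation}

Fix $Y\in V^{s-2}$. For each $S$, the vertices $x$ such that $(S,(Y,x))$ is good lie in at most $(t-1)-(s-2)=\beta^s$ cells. By~\eqref{eq:cell},
$$\sum_xa(Y,x)^s\big(1-b(Y,x)\big)\le\beta^sk\,a(Y)^s.$$
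Set $D'=\beta k^{1/s}|V|^{1-1/s}$. By H\"older's inequality, $\sum_xa(Y,x)(1-b(Y,x))\le D'a(Y)$. Summing over $Y$ and using~\eqref{eq:bad}, we obtain
$$\sum_uf(u)^{s-1}\le D'\sum_uf(u)^{s-2}+o(nD^{s-1}),$$
where $0^0=1$. Since $(D')^{s-2}(y-D')\le y^{s-2}(y-D')$ for all $y\ge0$, it follows that
$$\sum_uf(u)\le|V|D'+o(nD)\le\big(\beta(1+\eps)^2+o(1)\big)nD.$$
Substituting this into~\eqref{eq:phi} and rescaling $\eps$ completes the proof.
\end{proof}

\section{Matchings in sparse random subgraphs}\label{sec:matchings}

Write $\nu(R)$ for the size of a largest matching in $R$, and $B_p$ for the random subgraph of $B$ that keeps each edge independently with probability $p$. Define
$$g(\alpha)=1-\alpha+\alpha\log\alpha\qquad\text{and}\qquad\mu(\lambda)=\min_{0\le\alpha\le1}\big(2g(\alpha)+\lambda\alpha^2\big).$$
If $\lambda=ze^z$, then the minimum is attained at $\alpha=e^{-z}$, and $\mu(\lambda)=2-(2+z)e^{-z}$. The quantity
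$$\frac{\lambda\mu'(\lambda)}{\mu(\lambda)}=\frac z{2e^z-2-z}$$
is decreasing in $z$, and equals $1-1/s$ at $z=z_s$. Hence
\begin{equation}\label{eq:cs}
\max_{\lambda>0}\frac{\mu(\lambda)}{\lambda^{1-1/s}}=c_s,
\end{equation}
with the maximum attained at $\lambda_s=z_se^{z_s}$. Since $e-1>3/2$, we have $z_s<1$ and so $\lambda_s<e$. Also $\mu(\lambda)\le\lambda$ and $c_s\ge\mu(1)=0.544\ldots>1/2$, and therefore $\mu\le c_s\varphi$.

\begin{lemma}\label{lem:matching}
For every $\eps>0$, if $p$ is sufficiently small, then every graph $B$ satisfies
$$\E\,\nu(B_p)\le\Big(\frac{c_s}2+\eps\Big)\sum_{v\in V(B)}\varphi\big(p\,d_B(v)\big).
$$
\end{lemma}

We will construct an approximate fractional vertex cover of $B_p$. The recursion that we use comes from the cavity method for matchings, see~\cite{KS,BLS}. We start it at a carefully chosen fixed point, which makes its iterates a martingale.

\begin{proof}
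Put $\lambda_v=p\,d_B(v)$. If $\lambda_v>16$, then $c_s\varphi(\lambda_v)/2>1$, while deleting $v$ reduces $\nu$ by at most one. We may therefore assume that $\lambda_v\le16$ for all $v$, and hence that $\lambda_v\le4\varphi(\lambda_v)$. As $\mu\le c_s\varphi$, it suffices to prove that
\begin{equation}\label{eq:matching}
\E\,\nu(B_p)\le\frac12\sum_v\mu(\lambda_v)+o(1)\sum_v\lambda_v
\end{equation}
as $p\to0$, uniformly in $B$.

Choose $\alpha\in[0,1]^{V(B)}$ to minimise
$$\Phi(\alpha)=\sum_vg(\alpha_v)+p\sum_{uv\in E(B)}\alpha_u\alpha_v.$$
The inequality $2\alpha_u\alpha_v\le\alpha_u^2+\alpha_v^2$ shows that the minimum is at most $\frac12\sum_v\mu(\lambda_v)$. Minimising in a single coordinate gives $\alpha_v=e^{-a_v}$, where $a_v=p\sum_{u\in N_B(v)}\alpha_u$. Thus, with $\psi(r)=\min\{r/2,1\}$,
\begin{equation}\label{eq:Phi}
\Phi(\alpha)=\sum_v\Big(1-\alpha_v-\frac{a_v\alpha_v}2\Big)=\sum_v\E\,\psi\big(\mathrm{Poisson}(a_v)\big).
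\end{equation}

Let $R=B_p$. For each oriented edge of $R$, define
$$x^0_{u\to v}=\alpha_u\qquad\text{and}\qquad x^{j+1}_{u\to v}=\prod_{w\in N_R(u)\setminus\{v\}}\big(1-x^j_{w\to u}\big).$$
Given $R$ and $j$, let $\xi_{w\to u}$ be independent Bernoulli variables with means $x^j_{w\to u}$, and let $y^j(u)$ be the expectation of $\psi\big(\sum_{w\in N_R(u)}\xi_{w\to u}\big)$ over these variables.

Consider an edge $uv$ of $R$, and put $A_u=\sum_{w\ne v}\xi_{w\to u}$ and $A_v=\sum_{w\ne u}\xi_{w\to v}$. By considering which of $A_u$ and $A_v$ vanish, we see that
$$\psi\big(A_u+\mathbf 1[A_v=0]\big)+\psi\big(A_v+\mathbf 1[A_u=0]\big)\ge1.$$
The indicator $\mathbf 1[A_v=0]$ is independent of $A_u$ and has mean $x^{j+1}_{v\to u}$. Taking expectations gives
$$y^j(u)+y^j(v)\ge1-\big|x^{j+1}_{u\to v}-x^j_{u\to v}\big|-\big|x^{j+1}_{v\to u}-x^j_{v\to u}\big|.$$
Summing over the edges of a largest matching, we obtain, for every $j$,
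\begin{equation}\label{eq:vertexcover}
\nu(R)\le\sum_uy^j(u)+\sum_{(u,v)\,:\,uv\in R}\big|x^{j+1}_{u\to v}-x^j_{u\to v}\big|.
\end{equation}

To estimate the right-hand side, consider the branching process in which an individual of type $u$ has, independently for each $w\in N_B(u)$, a Poisson$(p)$ number of children of type $w$. Start from a root of type $u$. Give each individual of type $w$ in generation $j$ the value $\alpha_w$, and apply the recursion above towards the root, obtaining a value $X_u^j\in[0,1]$.

This value is affine in each of the values in generation $j$. Moreover, for an individual of type $v$, the product of $1-\alpha_w$ over its children has mean $e^{-a_v}=\alpha_v$. Hence $(X_u^j)_{j\ge0}$ is a martingale with mean $\alpha_u$. Its increments are orthogonal, so for every $J$,
\begin{equation}\label{eq:martingale}
\frac1J\sum_{j<J}\E\big|X_u^{j+1}-X_u^j\big|\le J^{-1/2}.
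\end{equation}
Also, by Poisson thinning, the analogue of $y^j(u)$ at the root has mean $\E\,\psi(\mathrm{Poisson}(a_u))$.

Finally, couple the branching process with a breadth-first exploration of $R$ from $u$, to depth $J+2$. At each individual, replacing Bernoulli variables by Poisson variables fails with probability at most $p\lambda_v$, where $v$ is its type. The probability of a child of a type already seen is at most $p$ times the current population. Since all $\lambda_v\le16$, the population has second moment $O_J(1)$, even conditionally on the root having a child. The coupling therefore fails with probability $O_J(p\lambda_u)$. In the same way, given $uv\in R$, the exploration of $R-uv$ from $u$ agrees with the branching process and avoids $v$ with probability $1-O_J(p)$.

Now take expectations in~\eqref{eq:vertexcover} and average over $j<J$. By~\eqref{eq:Phi} and~\eqref{eq:martingale},
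$$\E\,\nu(R)\le\Phi(\alpha)+\big(J^{-1/2}+O_J(p)\big)\sum_v\lambda_v.$$
Since $J$ is arbitrary, this proves~\eqref{eq:matching}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:count}}\label{sec:proofs}

We need two standard results. The first is a case of the concentration inequality of Boucheron, Lugosi and Massart~\cite{BLM}. If $Y$ is the size of the largest member of a fixed down-closed family that is contained in a $p$-random set, then for $x>0$,
\begin{equation}\label{eq:concentration}
\mathbb P(Y\ge\E Y+x)\le\exp\Big(-\frac{x^2}{2\E Y+2x/3}\Big).
\end{equation}
The second is the formula of Karp and Sipser~\cite{KS}, whose bipartite form follows from~\cite{BLS}. If $r\to\infty$ and $pr\to\lambda\in(0,e)$, then
\begin{equation}\label{eq:KS}
\E\,\nu\big((K_{r,r})_p\big)=\big(\mu(\lambda)+o(1)\big)r.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
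Let $\eps>0$ be small, and apply Theorem~\ref{thm:structure} with $k=1/p$, so that $m=p^{1-1/s}n^{2-1/s}\to\infty$. For each $(T,B,\EE)\in\T$, let $Y$ be the size of the largest subset of $E(B)\cap G(n,p)$ in which any two edges that meet in $B$ form a pair in $\EE$. Deleting one edge from each such pair leaves a matching. By Lemma~\ref{lem:matching},
$$\E Y\le\E\,\nu(B_p)+p^2|\EE|\le\Big(\frac{c_s}2+\eps\Big)(\beta+\eps)m+\eps m.$$
By~\eqref{eq:concentration}, the event $Y\ge\E Y+\eps^{1/3}m$ has probability at most $e^{-2\eps m}$ if $\eps$ is small enough. It is independent of the event $T\subset G(n,p)$. The probability that both events occur for some triple is thus at most
$$\sum_{(T,B,\EE)\in\T}p^{|T|}e^{-2\eps m}\le e^{-\eps m}\to0.$$
Every $K_{s,t}$-free $G\subset G(n,p)$ has a triple with $T\subset G(n,p)$ and $e(G)\le|T|+Y$. Hence with high probability every such $G$ has at most $\big(c_s\beta/2+O(\eps^{1/3})\big)m$ edges. This proves the upper bound.

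Suppose now that~\eqref{eq:furedi} is asymptotically sharp. We optimise the construction of~\cite{MS}. Let $r=\lfloor\lambda_s/p\rfloor$, and let $F$ be an extremal $K_{s,t}$-free graph on $\lfloor n/r\rfloor$ vertices; both $r$ and $n/r$ tend to infinity. Assign disjoint $r$-subsets of $[n]$ to the vertices of $F$. For each edge of $F$, take a largest matching of $G(n,p)$ between the two corresponding sets, and let $G$ be the union of these matchings.

Two vertices in the same set are neither adjacent nor have a common neighbour in $G$. A copy of $K_{s,t}$ in $G$ would therefore give one in $F$, so $G$ is $K_{s,t}$-free. The sizes of the matchings are independent and at most $r$. By~\eqref{eq:KS}, Chebyshev's inequality and~\eqref{eq:cs}, with high probability
$$e(G)=\big(\mu(\lambda_s)+o(1)\big)\,r\cdot\frac\beta2\Big(\frac nr\Big)^{2-1/s}=\Big(\frac{c_s\beta}2+o(1)\Big)p^{1-1/s}n^{2-1/s},$$
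which matches the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Apply Theorem~\ref{thm:structure} with $k=1$, so that $m=n^{2-1/s}$ and $|\T|\le e^{\eps m}$. A $K_{s,t}$-free graph is determined by its triple, by its intersection with the at most $2\eps m$ edges that appear in $\EE$, and by a matching in $B$.

A matching meets the edges at a vertex $v$ in one of $1+d_B(v)$ ways, and every edge has two endpoints. By Shearer's inequality~\cite{CGFS}, $B$ has at most $\prod_v(1+d_B(v))^{1/2}$ matchings. Now $\log_2(1+d)\le d^{2/3}$ for every integer $d\ge0$: this is checked directly for $d\le3$ (note that $\log_23<1.585<2^{2/3}$), and by comparing derivatives for $d\ge3$. Since $s\ge3$, we have $d^{2/3}\le\varphi(d)$, and so $B$ has at most $2^{(\beta+\eps)m/2}$ matchings.

There are therefore at most $2^{(\beta/2+O(\eps))m}$ graphs on $[n]$ containing no $K_{s,t}$. For $K_{3,3}$, the subgraphs of an extremal graph give a matching lower bound, since~\eqref{eq:furedi} is asymptotically sharp.
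\end{proof}

\end{document}
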